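\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage}

\theoremstyle{plain}
\newtheorem{main}{Main Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{rem}{Remark}
\newtheorem*{ques*}{Question}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Integral criteria and the ergodicity of translation flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine in which genera the ergodic properties of a translation flow can be decided by integrating a H\"older function along its Teichm\"uller geodesic. In genus two, a minimal flow is ergodic if and only if the integral of Forni's spectral gap diverges. There is no such criterion for ergodicity in higher genus, and none for unique ergodicity in any genus $g\ge2$. In every genus $g\ge3$ there are two exponentially asymptotic geodesics of which one is uniquely ergodic and the other is minimal but not ergodic.
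\end{abstract}
\maketitle

A \textbf{flat surface} $(X,\omega)$ consists of a compact Riemann surface of genus $g\ge2$ and a nonzero holomorphic 1-form. Away from the zero set $\Sigma$ we write $\omega=dx+i\,dy$ and $dA=dx\,dy$. We normalize the area to be 1 and denote the resulting moduli space by $\mathcal A_g^{(1)}$. The \textbf{vertical flow} is generated by $\partial_y$. It is \textbf{minimal} if every infinite half-orbit is dense, \textbf{ergodic} if $dA$ is ergodic, and \textbf{uniquely ergodic} if $dA$ is its only invariant probability measure. The \textbf{Teichm\"uller geodesic} of $\omega$ is $g_t\omega=e^tdx+ie^{-t}dy$. The \textbf{systole} $\delta(\omega)$ is the least flat length of a non-contractible closed curve.

Masur \cite{Masur} discovered that a minimal vertical flow is uniquely ergodic when $g_t\omega$ keeps returning to a compact set. Cheung and Eskin \cite{CE} allowed slow divergence, and Trevi\~no strengthened both results to an integral test.

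\begin{thm*}[\cite{Trevino}]
If $\int_0^\infty\delta(g_t\omega)^2\,dt=\infty$, then the vertical flow is uniquely ergodic.
\end{thm*}

Chaika and Trevi\~no \cite{CT} deduced that the logarithm law for the systole forces unique ergodicity. They also showed by an example of genus two that the corresponding bound on the Teichm\"uller distance does not, and they concluded that flat geometry is a better guide to ergodic properties than conformal geometry. All of these tests go in one direction. Masur's condition is not necessary \cite{CM}, and the exact geometric characterizations known to us concern special families, such as the double covers of tori in \cite{CE}. The problem behind this line of work is whether some better integrand gives a test that is both necessary and sufficient. We solve it for H\"older integrands.

To allow as many integrands as possible we use a very fine notion of distance. Put
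$$D(\omega,\omega')=\inf_f\ \operatorname*{ess\,sup}\|Df-I\|,$$
where $f:(X,\Sigma)\to(X',\Sigma')$ runs over bilipschitz homeomorphisms and $Df$ is computed in flat charts. When $D$ is small, the flat, hyperbolic and extremal lengths of all corresponding closed curves agree up to a factor $1+O(D)$, however short the curves are. A function $\Phi:\mathcal A_g^{(1)}\to[0,\infty)$ is \textbf{H\"older} if there are $C,\beta,r>0$ such that $|\Phi(\omega)-\Phi(\omega')|\le CD(\omega,\omega')^\beta$ whenever $D(\omega,\omega')\le r$. Every positive power of the systole is an example. A \textbf{sharp criterion} for a property is a H\"older function $\Phi$ such that a minimal vertical flow has the property if and only if
$$\int_0^\infty\Phi(g_t\omega)\,dt=\infty.$$

Our first result exhibits one. Following Forni \cite{Forni}, consider the bilinear form $(\alpha,\alpha')\mapsto\int(\alpha/\omega)(\alpha'/\omega)\,dA$ on holomorphic 1-forms. Let $1=\Lambda_1(\omega)\ge\dots\ge\Lambda_g(\omega)\ge0$ be its singular values with respect to the Hermitian form $\int|\alpha/\omega|^2dA$.

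\begin{main}\label{main:two}
A minimal vertical flow on a flat surface of genus two is ergodic if and only if
$$\int_0^\infty\big(1-\Lambda_2(g_t\omega)\big)\,dt=\infty.$$
\end{main}

This condition depends only on the path of Riemann surfaces. By the Rauch variational formula, their Jacobians move through Siegel space at speed $(1+\Lambda_2^2)^{1/2}$, in a suitable normalization. So the flow is ergodic exactly when the length traveled by time $T$ falls behind $\sqrt2\,T$ by an unbounded amount. Although the distance in moduli space does not detect the example of \cite{CT}, its conformal geometry does.

In higher genus, even the full flat geometry fails to decide the matter if it is known only asymptotically. Let $\Gamma$ be a finite index subgroup of the mapping class group of $(X,\Sigma)$. For surfaces with markings modulo $\Gamma$, define $D_\Gamma$ like $D$, using only maps which respect these markings. Two geodesics are \textbf{asymptotic in every finite cover} if for each $\Gamma$ there are markings with $D_\Gamma(g_t\omega,g_t\omega')\to0$.

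\begin{main}\label{main:asym}
Let $g\ge3$. Each of the following holds for some pair $\omega,\omega'\in\mathcal A_g^{(1)}$ with minimal vertical flows.
\begin{enumerate}
\item[(a)] $D(g_t\omega,g_t\omega')\le e^{-t/10}$ for all large $t$, one flow is uniquely ergodic, and the other is not ergodic.
\item[(b)] The geodesics are asymptotic in every finite cover, and exactly one of the flows is uniquely ergodic.
\end{enumerate}
\end{main}

A separate construction in genus two completes the classification.

\begin{main}\label{main:class}
Let $g\ge2$. There is a sharp criterion for ergodicity on $\mathcal A_g^{(1)}$ if and only if $g=2$. There is no sharp criterion for unique ergodicity on $\mathcal A_g^{(1)}$.
\end{main}

That divergence of the integral in Main Theorem \ref{main:two} implies ergodicity is implicit in \cite{Forni,Trevino}; see \cite{Frankel} for flat geometric estimates of the integrand. The new part is the converse. We prove it in \S\ref{sec:hodge}, in every genus under a gap hypothesis which is automatic in genus two. The argument is a matrix analogue of a theorem of Ivrii--Urba\'nski \cite[Theorem B.1]{IU} and Gumenyuk--Kourou--Moucha--Roth \cite{GKMR}, which characterizes finite angular derivatives by an integral of hyperbolic distortion.

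The examples are built from large Dehn twists, in the tradition of \cite{Keane,Gabai,BLMR}, on the surfaces described in \S\ref{sec:stairs}. In \S\ref{sec:realize} we show that a large class of nearest-neighbor averaging processes can be realized by flat surfaces. The geometry at a given time depends on three consecutive steps of the process, while the invariant measures depend on its long-term behavior. Main Theorem \ref{main:asym} then reduces to elementary computations, made in \S\ref{sec:asym}. Unique ergodicity in genus two is treated in \S\ref{sec:genus2}.

\begin{rem}
On a branched translation cover of a torus, every invariant measure of a minimal flow projects to Lebesgue measure and is therefore absolutely continuous. For such surfaces of genus two, Main Theorem \ref{main:two} also decides unique ergodicity.
\end{rem}

\begin{rem}
Some regularity must be imposed on $\Phi$, since otherwise one could take the indicator function of the property. Main Theorem \ref{main:class} concerns functions on all of $\mathcal A_g^{(1)}$. Our examples lie in hyperelliptic components, and in genus two they lie in $\mathcal H(1,1)$.
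\end{rem}

\begin{ques*}
Does the stratum $\mathcal H(2)$ carry a sharp criterion for unique ergodicity?
\end{ques*}

\section{The Hodge norm counts ergodic components}\label{sec:hodge}

\begin{prop}\label{prop:hodge}
Suppose that the vertical flow of $\omega$ is minimal, and let $1\le k\le g$.
\begin{enumerate}
\item[(a)] If $dA$ has at least $k$ ergodic components, then $\int_0^\infty(1-\Lambda_k(g_t\omega))\,dt<\infty$.
\item[(b)] The converse holds if $k=g$ or if $\limsup_{t\to\infty}\Lambda_{k+1}(g_t\omega)<1$.
\end{enumerate}
\end{prop}

Main Theorem \ref{main:two} is the case $k=g=2$. For $c\in H^1(X,\R)$ let
$$Q_t(c)=\min\int_X(\rho^2+e^{4t}\sigma^2)\,dA,$$
the minimum being over closed $L^2$ forms $\rho\,dx+\sigma\,dy$ in the class $c$. This positive definite quadratic form is $e^{2t}$ times the squared Hodge norm on $g_t(X,\omega)$, and it is non-decreasing in $t$. Let $W$ be the subspace on which it stays bounded as $t\to\infty$. Lemma \ref{lem:W} identifies $W$ with the invariant functions. Lemma \ref{lem:harnack} will show that a subspace on which $Q_t$ is nearly stationary can only turn slowly.

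\begin{lem}\label{lem:W}
If the vertical flow is minimal, then $\dim W$ is the number of ergodic components of $dA$.
\end{lem}

\begin{proof}
A function $f\in L^2$ is invariant if and only if $f\,dx$ is closed on $X\setminus\Sigma$. In that case it is closed on $X$, because functions vanishing near $\Sigma$ are dense in the Sobolev space $H^1$. Moreover $Q_t([f\,dx])\le\|f\|_2^2$. So $f\mapsto[f\,dx]$ maps the invariant functions to $W$.

If $c\in W$, its minimizers have $\rho_t$ bounded and $\sigma_t\to0$ in $L^2$. A weak limit is a closed form $\rho\,dx$ in the class $c$, so the map is onto. If $f\,dx=dv$, then off $\Sigma$ the function $v$ is locally an $H^1$ function of $x$ alone. It is thus continuous and constant along orbits. By minimality it is constant, so $f=0$.
\end{proof}

\begin{lem}\label{lem:harnack}
The eigenvalues of $\dot Q_t$ with respect to $Q_t$ are $2(1\pm\Lambda_i(g_t\omega))$, $1\le i\le g$. As quadratic forms, $-4\dot Q_t\le\ddot Q_t\le4\dot Q_t$.
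\end{lem}

\begin{proof}
Put $\lambda=e^{4t}$, let primes denote $\lambda$-derivatives, and let $\Pi(\rho\,dx+\sigma\,dy)=\sigma\,dy$. With $M=I+(\lambda-1)\Pi$, the minimizer $\eta$ for $c$ is characterized by $\langle M\eta,\zeta\rangle=0$ for all exact $L^2$ forms $\zeta$. It depends smoothly on $\lambda$, and $\eta'$ is exact. Hence $Q'=\|\Pi\eta\|^2$. Differentiating the characterization and taking $\zeta=\eta'$ gives
$$\lambda\|\Pi\eta'\|^2\le\langle M\eta',\eta'\rangle=-\langle\Pi\eta,\eta'\rangle\le\|\Pi\eta\|\,\|\Pi\eta'\|.$$
Therefore $Q''=2\langle\Pi\eta,\eta'\rangle$ lies in $[-2Q'/\lambda,0]$. The inequalities follow from $\dot Q=4\lambda Q'$ and $\ddot Q=16(\lambda Q'+\lambda^2Q'')$.

The first assertion is Forni's variational formula, and it suffices to check it at $t=0$. There $\eta=\Re(\varphi\omega)$ with $\varphi\omega$ holomorphic, so
$$Q_0=\int|\varphi|^2dA,\qquad \dot Q_0=4\int(\Im\varphi)^2dA=2\int|\varphi|^2dA-2\Re\int\varphi^2dA.$$
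Now diagonalize the symmetric bilinear form $\int\varphi^2dA$ in a unitary basis.
\end{proof}

\begin{lem}\label{lem:holder}
Each $\Lambda_i$ is H\"older with exponent $1/2$.
\end{lem}

\begin{proof}
Suppose $f:X\to\tilde X$ has $\|Df-I\|\le\varepsilon$ with $\varepsilon$ small. For $0\le s\le1$ it is $(1+O(\varepsilon))$-quasiconformal between the surfaces at time $s$. Identifying cohomology by $f$, we get $\tilde Q_s=(1+O(\varepsilon))Q_s$. By Lemma \ref{lem:harnack}, $\dot Q_0=(Q_s-Q_0)/s+O(s)Q_0$, and likewise for $\tilde Q$. Taking $s=\sqrt\varepsilon$, the two derivatives differ by $O(\sqrt\varepsilon)Q_0$. The min-max principle finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hodge}]
Write $\varepsilon(t)=1-\Lambda_k(g_t\omega)$. For (a), take a $k$-dimensional subspace $V\subset W$. The derivative of the bounded function $\log\det(Q_t|_V)$ is the trace of $\dot Q_t|_V$ with respect to $Q_t|_V$. By min-max this is at least $2\varepsilon(t)$.

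For (b), regard $Q$ as a matrix and solve $\dot G=\frac12GQ^{-1}\dot Q$ with $G(0)^TG(0)=Q_0$. Then $G^TG=Q$, and $u=Gc$ satisfies $\dot u=Au$, where $A$ is symmetric and
$$\dot Q=2G^TAG,\qquad\ddot Q=2G^T(\dot A+2A^2)G.$$
By Lemma \ref{lem:harnack}, the eigenvalues of $A$ are $1\pm\Lambda_i\in[0,2]$ and $-8A\le\dot A\le8A$. Thus
\begin{equation}\label{eq:offdiag}
|\langle\dot Av,w\rangle|\le8\langle Av,v\rangle^{1/2}\langle Aw,w\rangle^{1/2}.
\end{equation}
In particular $\varepsilon$ is Lipschitz, and being integrable it tends to $0$. So there is $\gamma>0$ such that for large $t$ the $k$ smallest eigenvalues of $A$ are at most $\varepsilon\le\gamma/2$ and the others are at least $\gamma$. Let $P$ be the spectral projection onto the small ones. In an eigenbasis $v_i$ with eigenvalues $\mu_i$, the nonzero entries of $\dot P$ are $\langle\dot Av_i,v_j\rangle/(\mu_i-\mu_j)$ with $i\le k<j$, and their transposes. By \eqref{eq:offdiag}, $\|\dot P\|^2\le C\varepsilon$.

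For a nonzero solution $u$ put $q=u-Pu$, $r=|q|^2/|u|^2$ and $E=\langle Aq,q\rangle/|u|^2\ge\gamma r$. Then
\begin{equation}\label{eq:growth}
\frac d{dt}\log|u|^2\le2\varepsilon+2E,\qquad \dot r\ge2E-2\|\dot P\|\sqrt r-r(2\varepsilon+2E).
\end{equation}
Since $2\|\dot P\|\sqrt r\le E/2+2\|\dot P\|^2/\gamma$, we have $\dot r\ge E/2-C_1\varepsilon$ as long as $r\le1/2$.

Fix a large $t_0$ with $C_1\int_{t_0}^\infty\varepsilon<1/2$. Let $T>t_0$ and suppose that $r(T)=0$. Integrating backwards from $T$, we find by continuity that
$$r(t)+\frac12\int_t^TE\le C_1\int_t^T\varepsilon<\frac12\qquad(t_0\le t\le T).$$
By \eqref{eq:growth}, $|u(T)|^2\le C_2|u(t_0)|^2$ with $C_2$ independent of $T$. Hence on the $k$-plane $V_T=G(T)^{-1}\operatorname{range}P(T)$ we have $Q_t\le Q_T\le C_2Q_{t_0}$ for all $t\le T$. Any limit of $V_T$ as $T\to\infty$ lies in $W$, and Lemma \ref{lem:W} applies.
\end{proof}

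\section{Staircases}\label{sec:stairs}

The following surfaces and moves are a special case of those in \cite{FZ,DU}. Fix $d\ge4$ and vectors
$$z_j=\big((-1)^jw_j,\ h_j\big),\qquad 1\le j\le d,$$
with positive \textbf{widths} $w_j$ and \textbf{heights} $h_j$. Terms with indices out of range are always zero or empty. For $1\le e\le d-1$ let $R_e$ be the parallelogram spanned by $z_e$ and $z_{e+1}$. For each $j$, glue the $z_j$-sides of $R_{j-1}$ and $R_j$ by translations so that $U_j=R_{j-1}\cup R_j$ closes up to an annulus. For $j=1$ and $j=d$ this glues two opposite sides of one parallelogram. We call the result a \textbf{staircase}. It lies in $\mathcal H(2g-2)$ if $d=2g$ and in $\mathcal H(g-1,g-1)$ if $d=2g+1$, and its vertex set is $\Sigma$. The edges with vector $z_j$ are homologous, and we call their class $z_j$ as well. A class $\xi\in H^1(X,\Sigma;\R)$ may take arbitrary values on $z_1,\dots,z_d$.

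Let $v_j=z_{j-1}+z_{j+1}$. The universal cover of $U_j$ is the strip between a $v_j$-periodic broken line $\beta_j$, with sides $z_{j\pm1}$, and its translate $\beta_j+z_j$. Replacing $z_j$ by $z_j+v_j$ leaves this strip unchanged. If the new vector is in the same open quadrant, we get a new staircase for the same surface. We call this the \textbf{move} $T_j$. It adds $h_{j-1}+h_{j+1}$ to $h_j$ and subtracts $w_{j-1}+w_{j+1}$ from $w_j$.

Given $\xi$, put $u_j=\xi(z_j)/h_j$. The move $T_j^a$ replaces $u_j$ by
\begin{equation}\label{eq:average}
\frac{h_ju_j+a(h_{j-1}u_{j-1}+h_{j+1}u_{j+1})}{h_j+a(h_{j-1}+h_{j+1})}.
\end{equation}
So moves do not increase $\osc u=\max u_j-\min u_j$.

\begin{lem}\label{lem:UE}
Suppose that a staircase admits an infinite sequence of moves in which every index occurs infinitely often. Then its vertical flow is minimal. It is uniquely ergodic if and only if $\osc u\to0$ for every $\xi$.
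\end{lem}

\begin{proof}
All heights tend to infinity. An upward ray from $\Sigma$ enters a parallelogram at its lowest vertex and stays inside for time at least $\min h_j$. So there is no vertical saddle connection, which implies minimality.

Represent $\xi$ by a smooth closed form $\eta$ vanishing near $\Sigma$, and put $\phi=\eta(\partial_y)$. Record the lower endpoint of each edge which a vertical segment crosses. Consecutive recorded points are joined by an upward edge. Thus the segment is homotopic, up to bounded corrections at its ends, to a concatenation of upward edges. It follows that $\int\phi\,d\nu\in[\min u_j,\max u_j]$ for every invariant probability measure $\nu$, at every stage. If $\osc u\to0$ for all $\xi$, then all such $\nu$ have the same asymptotic cycle. By Katok's theorem \cite{Katok}, an invariant measure of a translation flow without saddle connections is determined by its asymptotic cycle. So the flow is uniquely ergodic.

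Conversely, the edges $z_j$ have lengths tending to infinity and directions tending to the vertical. A long segment spends a proportion $O(r)$ of its length within distance $r$ of $\Sigma$. Hence every weak limit of normalized length on these edges is an invariant probability measure. If the flow is uniquely ergodic, it follows that $u_j\to\int\phi\,dA$ for all $j$.
\end{proof}

\section{Realizing averaging processes}\label{sec:realize}

Let $S_n=\{1\le j\le d: j\equiv n\bmod 2\}$.

\begin{defin}
A \emph{schedule} is a sequence of probability vectors $F_n=(F_n(1),\dots,F_n(d-1))$, defined for large $n$, such that $F_n(e)\ge e^{-Cn}$ for some $C$ and
$$F_n(j-1)+F_n(j)=F_{n+1}(j-1)+F_{n+1}(j)=:m_j^{n+1}\qquad(j\in S_{n+1}).$$
A \emph{solution} is a sequence of functions $u^n:S_n\to\R$, starting at any time, such that
\begin{equation}\label{eq:solution}
u_j^{n+1}=\frac{F_n(j-1)\,u_{j-1}^n+F_n(j)\,u_{j+1}^n}{m_j^{n+1}}.
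\end{equation}
\end{defin}

One may picture $d-1$ containers in a row, holding masses $F_n(e)$ of liquid. At each step, alternate pairs of neighbors are poured together and refilled. A solution records the concentration of a dye. In the surface, the containers will be the parallelograms.

Put $\tau_n=3\cdot2^{n-1}$ and $I_n=[\tau_{n-1}+n^2,\ \tau_n+(n+1)^2]$. These intervals cover a half-line.

\begin{prop}\label{prop:realize}
To every schedule $F$ one can associate a flat surface $\omega_F$ with minimal vertical flow, so that the following hold.
\begin{enumerate}
\item[(a)] The flow is uniquely ergodic if and only if $\osc u^n\to0$ for every solution.
\item[(b)] Suppose that for some solution and infinitely many $n$ there are $i,j\in S_n$ with $m_i^n$, $m_j^n$ and $|u_i^n-u_j^n|$ bounded away from zero. Then the flow is not ergodic.
\item[(c)] Let $F'$ be another schedule, $n$ large and $\varepsilon\ge0$ small. If $|F'_k(e)/F_k(e)-1|\le\varepsilon$ for all $e$ and for $k=n-1,n,n+1$, then
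$$D(g_t\omega_F,g_t\omega_{F'})=O\big(\varepsilon+\exp(-2^n/6)\big)\qquad(t\in I_n).$$
If $d$ is odd, one may replace $F_k(e)$ by $F_k(d-e)$ throughout the hypothesis.
\item[(d)] If $F'_n(e)/F_n(e)\to1$ for all $e$, the two geodesics are asymptotic in every finite cover.
\end{enumerate}
\end{prop}

We first build the surface and then prove the four assertions. For a function $f$ on $S_n$, write $[f]_j=f_{j-1}+f_{j+1}$, a function on $S_{n+1}$. There are unique positive functions $x^n$ on $S_n$ and $y^{n-1}$ on $S_{n-1}$ with $\sum x_j^n=1$ and
$$F_n(e)=x_j^n\,y_i^{n-1}\qquad\text{when }\{i,j\}=\{e,e+1\},\ j\in S_n.$$
Indeed, one solves successively along the row and then rescales. Their logarithms are $O(n)$ and depend in a Lipschitz way on $\log F_n$. By the definition of a schedule, $y^{n-1}[x^n]=x^{n+1}[y^n]$. Put
$$\bar h^n=\exp(2^n)\,x^n,\qquad\bar w^{n-1}=\exp(-2^n)\,y^{n-1},\qquad\epsilon_n=\exp(-2^n/3).$$

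\begin{lem}\label{lem:build}
There is a flat surface $\omega_F$ of area 1 with a sequence of staircases $(z^{n-1},z^n)$, $n$ large, where $z_j^n=((-1)^nw_j^n,h_j^n)$ for $j\in S_n$, such that
$$z^{n+1}=z^{n-1}+a^{n+1}[z^n],\qquad h^n=(1+O(\epsilon_n))\bar h^n,\qquad w^{n-1}=(1+O(\epsilon_n))\bar w^{n-1}.$$
Each $a_j^{n+1}$ is a positive multiple of $n!$. In the $n$-th staircase $(z^{n-1},z^n)$, the area of $R_e$ is $(1+O(\epsilon_n))F_n(e)$.
\end{lem}

\begin{proof}
Start with $h^n=\bar h^n$ for two consecutive large $n$. Inductively, let $a_j^{n+1}$ be the multiple of $n!$ which brings $h_j^{n+1}=h_j^{n-1}+a_j^{n+1}[h^n]_j$ closest to $\bar h_j^{n+1}$. The relative error is at most $n!\exp(-2^n+O(n))\le\epsilon_{n+1}$. Consequently
$$a^{n+1}=(1+O(\epsilon_n))\frac{\bar h^{n+1}}{[\bar h^n]}=(1+O(\epsilon_n))\frac{\bar w^{n-1}}{[\bar w^n]}.$$
So $\bar w$ satisfies the recursion $w^{n-1}=w^{n+1}+a^{n+1}[w^n]$ up to a factor $1+O(\epsilon_n)$. Solve this recursion exactly, backwards from $(\bar w^L,\bar w^{L+1})$. Its coefficients are positive, so by induction $|\log(w^{n-1}/\bar w^{n-1})|\le C\sum_{k\ge n}\epsilon_k=O(\epsilon_n)$. Let $L\to\infty$ along a subsequence.

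The area of $R_e$ is $h_j^nw_i^{n-1}+h_i^{n-1}w_j^n=(1+O(\epsilon_n))F_n(e)$. The total area does not depend on $n$, so it equals 1.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:realize}]
Minimality follows from Lemma \ref{lem:UE}.

(a) For a class $\xi$ put $\tilde u_j^n=\xi(z_j^n)/h_j^n$. By \eqref{eq:average} this sequence is bounded, and it satisfies \eqref{eq:solution} with error $O(\epsilon_n)\sup|\tilde u|$. Averaging does not increase sup norms, and the errors are summable. So for large $L$, the sequence $\tilde u$ is uniformly close, on $n\ge L$, to the solution which agrees with it at time $L$. Conversely, a given solution is uniformly close to the sequence $\tilde u$ which agrees with it at times $L-1$ and $L$. Now apply Lemma \ref{lem:UE}.

(b) By the preceding paragraph, the hypothesis also holds for some $\tilde u$. Let $\phi=\eta(\partial_y)$ as in Lemma \ref{lem:UE}. For $j\in S_n$, the annulus $U_j$ of the $n$-th staircase has area $m_j^n+o(1)$. A vertical segment crossing it is homotopic to $z_j^n$ together with boundary arcs of length $O(\max h^{n-1})=o(h_j^n)$. So the mean of $\phi$ over $U_j$ is $\tilde u_j^n+o(1)$. The crossing times tend to infinity, so these annuli are asymptotically invariant under the flow for any fixed time. If the flow were ergodic, the mean ergodic theorem would force the mean of $\phi$ over such sets, of area bounded below, to tend to $\int\phi\,dA$. This contradicts the hypothesis.

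(c) Reversing the indices of a staircase with $d$ odd does not change the surface, so it suffices to treat the first hypothesis. Let $\varepsilon'=\varepsilon+\epsilon_{n-1}$. All widths and heights of the two $n$-th staircases, and the areas of their parallelograms, agree up to factors $1+O(\varepsilon')$. From now on we measure all vectors after applying $g_t$.

Suppose first that $\tau_{n-1}+n^2\le t\le\tau_n-n^2$. Then the $z^{n-1}_i$ are nearly horizontal and the $z^n_j$ are nearly vertical. The affine maps between corresponding parallelograms therefore have derivative $I+O(\varepsilon')$, and they agree along edges.

Suppose now that $\tau_n-n^2\le t\le\tau_n+(n+1)^2$. The annuli $U_j$, $j\in S_{n+1}$, tile the surface, and their boundaries consist of edges $z^n_i$. Fix one of them. It is covered by the strip between $\beta$ and $\beta+b$, with period $v$ and $b=z_j^{n-1}$. Its area is $m=|b\times v|\ge e^{-O(n)}$, while $|v|^2\le\exp(-2^n+O(n^2))$. Primes will denote the corresponding objects for $F'$.

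Let $L$ be the linear map which sends $v$ to $v'$, and sends the normal component of $b$ to that of $b'$. These components have lengths $m/|v|$ and $m'/|v'|$, so $L=I+O(\varepsilon')$. Since $Lb-b'$ is parallel to $v'$, there is $k\in n!\,\mathbb Z$ with $|Lb-b'-kv'|\le n!\,|v'|$. Let $\psi:\beta\to\beta'$ be affine on each edge and fix the origin, which we place at corresponding vertices. On the other boundary put $\psi(p+b)=\psi(p)+b'+kv'$.

The function $\psi-L$ is $v$-periodic and bounded by $O(n!\,|v|)$. It is $O(\varepsilon')$-Lipschitz on each of the two boundary curves, because their edges point into a single quadrant. The two curves are at distance at least $m/|v|-2|v|$, and $n!\,|v|^2/m\le\epsilon_{n-1}$. So $\psi-L$ is $O(\varepsilon')$-Lipschitz on their union. Extend each coordinate $\chi$ of $\psi-L$ to the plane by McShane's formula
$$p\mapsto\inf_q\big(\chi(q)+\operatorname{Lip}(\chi)|p-q|\big),$$
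which preserves periodicity and the Lipschitz constant. Adding $L$ gives a map $f$ of the plane for which $f-\mathrm{id}$ is $O(\varepsilon')$-Lipschitz. It is thus a homeomorphism, it carries the strip onto the primed strip, and it descends to the annuli. These maps are affine on the boundary edges, so they fit together.

(d) Each staircase gives a marking by a fixed model staircase, and $T_j$ changes this marking by a Dehn twist in the $j$-th annulus of the model. We may assume that $\Gamma$ is normal. It then contains all $n!$-th powers once $n$ is large. So the markings given by the $n$-th staircases are eventually constant modulo $\Gamma$. The maps in (c) respect these markings up to twists with exponents $k\in n!\,\mathbb Z$. Hence the estimate in (c) holds for $D_\Gamma$.
\end{proof}

\section{Asymptotic geodesics in genus at least 3}\label{sec:asym}

In the first example there is a gate near each end of the row. One schedule only ever opens the left gate. The other opens the two gates in turn. By symmetry, the geometry cannot tell which gate is open.

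\begin{proof}[Proof of Main Theorem \ref{main:asym}(a)]
Let $d=2g+1$ and $c=1/(2g-2)\le1/4$. For $k$ large and $n\in\{2k,2k+1\}$ put
$$F_n=(c-\lambda_k,\ \lambda_k,\ c,\dots,c,\ \rho_k,\ c-\rho_k).$$
Here $\rho_k=2^{-k}$ for all $k$, while $\lambda_k=2^{-k}$ for odd $k$ and $\lambda_k=c/2$ for even $k$. Define $F'$ in the same way, but exchange $\lambda_k$ and $\rho_k$ whenever $4$ divides $k$. Both are schedules.

Three consecutive values of $n$ involve two consecutive values of $k$, and for the odd one $F_n=F_n'$ is a palindrome. So Proposition \ref{prop:realize}(c) applies for every large $n$ with $\varepsilon=0$, possibly after reversal. As $t\le3\cdot2^{n-1}+(n+1)^2$ on $I_n$, the distance is eventually at most $e^{-t/10}$.

For $F$, start a solution at a large even time with value 1 at $j=2g$ and 0 elsewhere. By \eqref{eq:solution},
$$u_{2g}^{2k+2}\ge(1-\rho_k/c)\,u_{2g}^{2k},$$
so $u_{2g}^{2k}\ge3/4$ for all $k$. The mean $\sum_jm_j^nu_j^n$ is conserved and equals $c$, so some $u_j^{2k}$ is at most $1/4$. All $m_j^{2k}$ are at least $c$. By Proposition \ref{prop:realize}(b), the flow of $\omega_F$ is not ergodic.

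For $F'$, read \eqref{eq:solution} as an expectation for a random walk on $\{1,\dots,d\}$ running backwards in time. From either endpoint, the walk crosses the link $\{e,e+1\}$ with probability at least $F'_n(e)$. This is always at least $c/2$ when $e\ne2,2g-1$. For each of those two links it equals $c/2$ at two consecutive times in every period of eight. So from any position, with probability bounded below, the walk reaches the link $\{3,4\}$ within a bounded time and stays on it until a fixed bounded number of steps has elapsed. Hence $\osc u^n$ decays geometrically, and the flow of $\omega_{F'}$ is uniquely ergodic.
\end{proof}

The second example uses no symmetry. A small reservoir receives liquid from a large one only through an intermediate vessel, which is rinsed many times before each delivery. A slight change in each rinse decides whether the total delivery is finite. The phenomenon is analogous to the instability of the Liouville property found by Lyons \cite{Lyons}.

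\begin{proof}[Proof of Main Theorem \ref{main:asym}(b)]
Let $d=2g$ or $2g+1$. Put $F_n(e)=1/d$ for $e\ge6$, let $F_n(5)$ make the total 1, and define the first four entries by
\begin{align*}
F_{2k}&:\quad 2^{-k}(p_k,\ 2-p_k,\ q_k-2,\ 2\theta_{k-1}-q_k),\\
F_{2k+1}&:\quad 2^{-k}(p_k,\ 1-p_k,\ q_k-1,\ \theta_k-q_k).
\end{align*}
Each large $k$ is either \emph{open}, with $(p_k,q_k,\theta_k)=(\frac12,\frac52,3)$, or \emph{closed}, with $\theta_k\in[\frac{11}4,3]$, $p_k=1-2^{-k}$ and $q_k=\theta_k-2^{-k}$. Any such choice gives a schedule.

Divide the large integers $k$ into consecutive blocks, indexed by $i\ge2^{16}$. The $i$-th block consists of $l_i=\lfloor\log_2i\rfloor$ closed values followed by one open value. At its closed values take $\theta_k=3$ for $F$, and $\theta_k=3-l_i^{-1/2}$ for $F'$. Then $F'_n(e)/F_n(e)\to1$ for every $e$. So the geodesics are asymptotic in every finite cover.

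Changing the weights in \eqref{eq:solution} by summable amounts does not affect whether all solutions have $\osc u^n\to0$. We may therefore discard all terms $O(2^{-k})$ in the weights. The values at $j\ge5$ then evolve by themselves, under a fixed averaging rule, and converge to a constant. Restarting at a late time and subtracting this constant, we see that it suffices to consider solutions which vanish for $j\ge5$.

Write $Y=u_2^{2k}$ and $Z=u_2^{2k}-u_4^{2k}$. Two applications of \eqref{eq:solution} give
\begin{align*}
k\text{ closed}:&\quad (Y,Z)\mapsto(Y,\ rZ),\qquad r=\frac{\theta_k-2}{\theta_k-1},\\
k\text{ open}:&\quad (Y,Z)\mapsto\Big(Y-\frac Z8,\ \frac Y4+\frac Z{16}\Big).
\end{align*}
Each of our solutions is dominated by a multiple of one which begins a block with $Y=1$ and $Z=0$. For that one, $Y/4\le Z\le Y$ after every open value. So each later block multiplies $Y$ by $1-\kappa_ir_i^{l_i}$, where $\kappa_i\in[\frac1{32},\frac18]$ and $r_i$ is the value of $r$ in the block. By Proposition \ref{prop:realize}(a), the flow is uniquely ergodic if and only if $\sum_ir_i^{l_i}=\infty$.

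For $F$ we have $r_i=1/2$, so $r_i^{l_i}\ge1/i$ and the series diverges. For $F'$ we have $r_i\le\frac12(1-\frac12l_i^{-1/2})$. Each value $l$ is taken by at most $2^l$ of the $l_i$, so the series is at most $\sum_le^{-\sqrt l/2}<\infty$.
\end{proof}

\section{Unique ergodicity in genus 2}\label{sec:genus2}

Here we assemble a uniquely ergodic geodesic from pieces of two geodesics which are not uniquely ergodic. Throughout this section $d=5$ and $N_n=2^{3^n}$, so that $N_{n+1}=N_n^3$.

\begin{prop}\label{prop:splice}
There are $\omega,\omega^0,\omega^1\in\mathcal H(1,1)$ with minimal vertical flows, of which only the first is uniquely ergodic, and times $t_n\uparrow\infty$ and $s_n\ge0$, such that $t_{n+1}-t_n=O(\log N_n)$ and
$$D(g_{t_n+t}\,\omega,\ g_{s_n+t}\,\omega^i)=O(1/N_n)\qquad(0\le t\le t_{n+1}-t_n,\ \ i\equiv n\bmod2).$$
For $n$ of a given parity, the intervals $[s_n,s_n+t_{n+1}-t_n]$ are disjoint.
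\end{prop}

The pieces will be joined at moments when $R_3\cup R_4$ has almost collapsed to a vertical slit. Affine maps of these thin parallelograms are useless for comparing surfaces, so we use closed forms instead. A \emph{bounded closed form} is one which is locally the differential of a Lipschitz function.

\begin{lem}\label{lem:deform}
Let $\omega$ and $\omega'$ be given by staircases. Suppose that the difference of their periods is represented on $(X,\omega)$ by a complex bounded closed form $\eta$ of pointwise norm at most $\varepsilon<1$. Then $D(\omega,\omega')\le\varepsilon$.
\end{lem}

\begin{proof}
For $0\le s\le1$, local primitives of $\omega+s\eta$ are bilipschitz charts off $\Sigma$, and are branched covers of unchanged degree at $\Sigma$. This gives a continuous path of marked surfaces, of varying area, in the same stratum. It has the same periods as the linear interpolation between the two staircases. The period map is a local homeomorphism, so the two paths coincide. The identity map of $X$ then has the required derivative.
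\end{proof}

\begin{lem}\label{lem:slit}
Let $\ell>0$ be small. Suppose that $z_1,z_2,z_3/\ell,z_4/\ell,z_5/\ell$ are sufficiently close to $(0,1),(1,0),(0,4),(0,2),(0,1)$. Then every real class $\xi$ with $|\xi(z_j)|\le\varepsilon|z_j|$ for all $j$ is represented by a bounded closed form of norm $O(\varepsilon)$.
\end{lem}

\begin{proof}
Parametrize each boundary of $U_4=R_3\cup R_4$ by height modulo $h_3+h_5$, with $[0,h_3]$ corresponding to $z_3$. A horizontal segment which enters $U_4$ at the parameter $y$ leaves at $y-h_4$. It re-enters if it leaves through $z_5$. So $U_4$ is the union of three horizontal bands running from $z_3$ to $z_3$, which enter along
$$[0,h_4-h_5],\qquad[h_4-h_5,h_4],\qquad[h_4,h_3].$$
Each has height comparable to $\ell$. The edge $z_5$ crosses the second band, $z_4$ crosses the first two, and $z_3$ crosses all three, each exactly once. Hence there is a form $\sigma\,dy$ on $U_4$, with $\sigma=O(\varepsilon)$ constant on each band, which has the prescribed periods on $z_3,z_4,z_5$. It is closed.

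The parallelograms $R_1$ and $R_2$ are nearly rectangles. On $R_1$ use the constant form with the prescribed periods. On $\partial R_2$ a primitive is now determined. It differs from an affine function with gradient $O(\varepsilon)$ by a function which vanishes on the $z_2$-sides and is $O(\varepsilon)$-Lipschitz on the $z_3$-sides. So it is $O(\varepsilon)$-Lipschitz, and it extends to $R_2$ with the same constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:splice}]
\emph{The moves.} Call a vector of heights \emph{$n$-standard} if $h_2\le3h_5$ and $(h_1,h_3,h_4)/h_5$ equals $(2N_n,4,2)$ up to relative errors at most $1/N_n$. We only consider $n\ge n_0$, with $n_0$ large. Let $\mathcal B_n$ be the following sequence of moves, performed from left to right, where $N=N_{n+1}$:
$$\mathcal B_n:\qquad T_4,\quad T_2^N,\quad T_5^b,\quad T_4^2,\quad T_3,\quad T_1^N.$$
For $\omega$, start from $n_0$-standard heights and perform $\mathcal B_{n_0},\mathcal B_{n_0+1},\dots$. In each block choose $b$ to bring $h_5$ as close as possible to $h_2/2$. Then $b\asymp NN_n$, and $\mathcal B_n$ turns $n$-standard heights into $(n+1)$-standard ones. From now on $b$ is fixed as part of $\mathcal B_n$. If $\mathcal B_n$ is applied to other $n$-standard heights with the same $h_1$, the resulting heights change by factors $1+O(1/N_n)$.

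For $\omega^i$, start from $n$-standard heights, where $n\in\{n_0,n_0+1\}$ has the parity of $i$. Perform $\mathcal B_n,\mathcal C_n,\mathcal B_{n+2},\mathcal C_{n+2},\dots$, where, with $M=N_{n+2}$,
$$\mathcal C_n:\qquad T_2^M,\quad T_5^{b'},\quad T_4^2,\quad T_3^2,\quad T_1^{c'}.$$
Choose $b'$ to bring $h_5$ closest to $Mh_2$, and $c'$ to bring $h_1$ closest to $2Mh_5$. Then $b'\asymp M^2N_{n+1}$, $c'\asymp M^2$, and the heights after $\mathcal C_n$ are $(n+2)$-standard.

\emph{The widths.} Suppose that $w_2=1$ is the largest width at the end of $\mathcal B_n$. Undoing the moves, we find at its beginning that $w_2\ge Nw_1\ge N^2$ and $w_3,w_4,w_5=O(b)$. For $\mathcal C_n$ we find in the same way that $w_2\ge Mw_1\ge Mc'$ and $w_3,w_4,w_5=O(b')$. In both cases $w_2$ is again the largest.

Now run the recursion backwards from equal widths at the end of a distant block, normalize the area to 1, and pass to a subsequential limit. The limiting widths are positive. Indeed, if one vanished, the later moves would force its neighbors, and eventually all widths, to vanish. This defines the three surfaces, and their flows are minimal by Lemma \ref{lem:UE}. On each of them, for $j\ne2$,
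\begin{equation}\label{eq:widths}
w_j/w_2=O(N_n^{-2})\ \text{ before }\mathcal B_n,\qquad w_j/w_2=O(N_{n+1}^{-2})\ \text{ after }\mathcal B_n.
\end{equation}
Since the area is 1, we have $h_1w_2=1+O(1/N_n)$ at both moments.

\emph{The invariant measures.} By \eqref{eq:average}, up to errors $O(1/N_n)\max|u_j|$, the blocks act by
\begin{align*}
\mathcal B_n:&\quad u\mapsto\Big(u_1,\ u_1,\ \frac{u_1+u_*}2,\ u_*,\ u_*\Big),\qquad u_*=\frac{4u_3+2u_4+u_5}7,\\
\mathcal C_n:&\quad u\mapsto(u_1,\ u_1,\ u_4,\ u_4,\ u_4).
\end{align*}
On $\omega$, each further block multiplies $u_*-u_1$ by $5/7$, up to these errors. So $\osc u\to0$ and the flow is uniquely ergodic. On $\omega^i$, the pair $\mathcal B_n,\mathcal C_n$ fixes $(0,0,1,1,1)$ up to errors whose sum is small. So that flow is not uniquely ergodic.

\emph{The comparison.} Let $t_n$ and $s_n$ be the values of $\log h_1$ just before $\mathcal B_n$, on $\omega$ and on $\omega^i$ respectively. The block $\mathcal B_n$ multiplies $h_1$ by $(1+o(1))N_{n+1}^2$, and $\mathcal C_n$ multiplies it by a further large factor. This gives the assertions about the intervals.

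Put $\omega'=g_{s_n-t_n}\omega^i$. Identify the homology of $\omega$ and $\omega'$ using the staircases before $\mathcal B_n$. The staircases after $\mathcal B_n$ give the same identification, since the moves are the same. By \eqref{eq:widths}, Lemma \ref{lem:slit} applies to the first staircase on $g_{t_n}\omega$, with $\ell=1/(2N_n)$. It also applies to the second on $g_{t_{n+1}}\omega$, with $\ell=1/(2N_{n+1})$.

At time $t_n$ the vertical periods of the two surfaces differ on each $z_j$ by $O(|z_j|/N_n)$, because both vectors of heights are $n$-standard. At time $t_{n+1}$ the same is true of the horizontal periods, by \eqref{eq:widths} and the estimate on $h_1w_2$. Represent each of these two differences by a bounded closed form of norm $O(1/N_n)$.

After flowing for time $s$, a horizontal difference $\rho\,dx+\sigma\,dy$ becomes $\rho\,dx+e^{2s}\sigma\,dy$ in the new flat coordinates. A vertical difference becomes $e^{-2s}\rho\,dx+\sigma\,dy$. So the horizontal bound persists backwards in time and the vertical bound persists forwards. Both hold on $[t_n,t_{n+1}]$, and Lemma \ref{lem:deform} completes the proof.
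\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main:class}]
In genus two, $1-\Lambda_2$ is a sharp criterion for ergodicity, by Main Theorem \ref{main:two} and Lemma \ref{lem:holder}.

Let $g\ge3$. The integrals of a H\"older function along the two geodesics of Main Theorem \ref{main:asym}(a) converge or diverge together. So no H\"older function is a sharp criterion for ergodicity or for unique ergodicity.

Finally, suppose that $\Phi$ is a sharp criterion for unique ergodicity in genus two, with H\"older exponent $\beta$. Its integrals along the geodesics of $\omega^0$ and $\omega^1$ are finite. By Proposition \ref{prop:splice}, for large $n_1$,
$$\int_{t_{n_1}}^\infty\Phi(g_t\omega)\,dt\le\sum_{i=0,1}\int_0^\infty\Phi(g_t\omega^i)\,dt+C\sum_nN_n^{-\beta}\log N_n<\infty.$$
This is impossible, since the vertical flow of $\omega$ is uniquely ergodic.
\end{proof}

\end{document}
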